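\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Sy}{\mathcal S}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\od}[1]{\langle #1\rangle}

\begin{document}

\title{On Casson's problem for alternating plumbings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K41, 57K10}
\keywords{Rational homology balls, plumbings, arborescent links, cubiquitous lattices}

\begin{abstract}
We determine which $3$-manifolds plumbed along a forest with nonzero weights of alternating signs bound smooth rational homology balls. The correction terms are a complete obstruction. This proves a conjecture of Greene and Owens for the corresponding alternating arborescent links, with any number of branch points.
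\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s:int}

An old problem of Casson \cite[Problem~4.5]{Ki} asks which rational homology $3$-spheres bound smooth rational homology $4$-balls. The double branched cover of a slice knot bounds such a ball, and much of the progress on the slice-ribbon conjecture has come from solving Casson's problem in a family of branched covers.

Lisca solved it for lens spaces and their connected sums \cite{Li1,Li2}. Lecuona \cite{Le1} solved it for three-legged plumbings with central weight at most $-3$, other weights at most $-2$, and $\sum(a_i-3)<-1$, where the $-a_i$ are the weights. Further families with one branch point, or with a cyclic graph, are treated in \cite{GJ,Le2,AGLL,BrS}. In these works one typically lists the plumbing lattices that embed in a diagonal lattice, as Donaldson's theorem \cite{Do} requires, and then builds the balls family by family. The lists are already long for one branch point.

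Greene and Owens \cite{GO} proposed a general answer for alternating links. A lattice is \textbf{cubiquitous} if it embeds in some $\Z^n$ so as to meet every cube $x+\{0,1\}^n$, $x\in\Z^n$. Building on \cite{GJ}, they showed that if the double branched cover of a non-split alternating link bounds a rational homology ball, then its chessboard lattice is cubiquitous. They conjectured the converse, and proved it for lattices of rank $n$ and determinant $4^n$. See \cite{BrS,CSSSZ} for further cases.

Here we study \textbf{alternating forests}: finite forests $\Gamma$ with nonzero integer weights, in which adjacent vertices have weights of opposite signs. There is no restriction on the shape of $\Gamma$ or on the size of the weights. Let $M_\Gamma$ be the plumbing of disc bundles over spheres along $\Gamma$, where we take the boundary connected sum over the components, and let $Y_\Gamma:=\partial M_\Gamma$. Then $Y_\Gamma$ is the double branched cover of an alternating arborescent link $L_\Gamma$, which bounds twisted bands plumbed along $\Gamma$. The family of the manifolds $Y_\Gamma$ has the following properties.
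\begin{itemize}
\item It is closed under connected sum and orientation reversal.
\item It contains the boundary of every plumbing tree whose weights $-a_v$ satisfy $a_v\geq2$ at all vertices and $a_v>\deg v$ at the vertices of degree at least $3$. In particular it contains all lens spaces, and the Seifert spaces with any number $k$ of legs and central weight at most $-k-1$.
\end{itemize}
For the second property, blow up a $(+1)$-vertex on each edge and absorb the resulting $0$-vertices, which have degree $2$ \cite{Ne}.

Blowing up $|w|-1$ leaves at each vertex of weight $w$, we may and will assume that all the weights are $\pm1$. Let $n$ and $m$ be the numbers of positive and negative vertices, and let $R_\Gamma$ be the $n\times m$ matrix of zeros and ones that records which of them are adjacent. Let $\Lambda_\Gamma$ be the lattice with Gram matrix $\Id+R_\Gamma R_\Gamma^t$. We write $O(n,m;\Z)$ for the group of integer matrices preserving the form $\Id_n\oplus-\Id_m$.

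\begin{thm}\label{t:main}
For an alternating forest $\Gamma$ the following are equivalent.
\begin{itemize}
\item[$(1)$] $Y_\Gamma$ bounds a smooth rational homology ball.
\item[$(2)$] The correction terms of $Y_\Gamma$ vanish on an orbit of a subgroup of $H^2(Y_\Gamma;\Z)$ of order $|H^2(Y_\Gamma;\Z)|^{1/2}$.
\item[$(3)$] The lattice $\Lambda_\Gamma$ is cubiquitous.
\item[$(4)$] $R_\Gamma$ is the upper right block of a matrix in $O(n,m;\Z)$.
\end{itemize}
When they hold, the ball $W$ can be chosen with $H_1(Y_\Gamma;\Z)\to H_1(W;\Z)$ surjective.
\end{thm}

Since $\Lambda_\Gamma$ is a chessboard lattice of $L_\Gamma$ (see Section~\ref{s:cand}), we obtain:

\begin{cor}\label{c:GO}
The Greene--Owens conjecture holds for the link $L_\Gamma$ of every alternating forest $\Gamma$.
\end{cor}

\begin{cor}\label{c:cob}
Whether two manifolds $Y_\Gamma$ and $Y_{\Gamma'}$ are rational homology cobordant is determined by their correction terms, and can be decided by a finite computation. If $Y_\Gamma$ bounds a rational homology ball and the prime $p$ does not divide $|H_1(Y_\Gamma;\Z)|$, then $Y_\Gamma$ bounds a $\Z/p$-homology ball.
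\end{cor}
\begin{proof}
Apply Theorem~\ref{t:main} to $Y_\Gamma\#-Y_{\Gamma'}$. Condition $(3)$ is a finite check, since a lattice has finitely many embeddings in $\Z^n$. For the last claim, $H_1(W,Y_\Gamma)=0$ gives $H_2(W)=H_3(W)=0$ by duality, and $H_1(W)$ is a quotient of $H_1(Y_\Gamma)$.
\end{proof}

Two things are not proved here. We do not treat the alternating arborescent links whose tree has a branch point of weight zero; these include the graphs of \cite{Le1} with central weight exactly $-3$. Also, our balls are not constructed as branched covers, so we make no claim about ribbon surfaces for $L_\Gamma$.

The strategy is as follows. The content of the theorem is $(4)\Rightarrow(1)$, and we prove it without listing the solutions and without using the classifications of \cite{Li1,Li2,Le1}. Condition $(4)$ places the vertices of $\Gamma$ in a unimodular lattice together with a second graph $B$, which has as many vertices and edges as $\Gamma$. We show that the vertices of $\Gamma$ are represented by spheres, meeting as $\Gamma$ prescribes, in a closed $4$-manifold with $b_2=n+m$. The ball is their complement. For the induction to work we allow extra spheres, which close cycles in the graph. A count of edges shows that some component of $B$ is a tree, and the ends of this tree always reveal a simplification.

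Several ingredients come from earlier work. The leaves of $B$ correspond to the basis vectors that hit only two vertices, on which Lisca's contractions \cite{Li1} are based. Lecuona \cite{Le1} observed that basis vectors suggest blow-downs. Both chessboard lattices are used together by Owens and Swenton \cite{OSw}. The combination of correction terms with Elkies' theorem follows \cite{OS,OSt}. Absorption is a move of Neumann's calculus \cite{Ne}, and closing cycles reverses the cutting of cycles of tom Dieck and Petrie \cite{tDP}.

In Section~\ref{s:cand} we analyze the obstruction, define systems and their contractions, and state Theorem~\ref{t:contr}, which says that a contraction always exists. In Section~\ref{s:balls} we construct the balls and deduce Theorem~\ref{t:main}. Sections~\ref{s:red} to~\ref{s:proof} contain the proof of Theorem~\ref{t:contr}, which is purely combinatorial.

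\section{The candidates}\label{s:cand}

\noindent\textbf{Alternating forests and their links. }
Let $\Gamma$ be an alternating forest with weights $\pm1$, and write $R:=R_\Gamma$. Let $A^+$ and $A^-$ be its sets of positive and negative vertices. The set $A:=A^+\sqcup A^-$ is a basis of $L:=H_2(M_\Gamma;\Z)$, with Gram matrix
$$\begin{pmatrix}\Id&R\\R^t&-\Id\end{pmatrix}.$$
The orthogonal projections of the vectors of $A^+$ form a basis of $(A^-)^\perp\subseteq L$, with Gram matrix $\Id+RR^t$. Thus $(A^-)^\perp=\Lambda_\Gamma$. It is the intersection lattice of the positive definite manifold $X^+$ obtained by blowing down $A^-$. In the same way, blowing down $A^+$ gives a negative definite manifold $X^-$, with form $-(\Id+R^tR)$. Both have boundary $Y_\Gamma$, which is therefore a rational homology sphere.

We recall the standard description of the link $L_\Gamma$ \cite{BS,Mo}. Choose chords of a circle, one for each vertex, whose endpoints interlace exactly when the vertices are adjacent. Draw the positive chords inside the circle and the negative ones outside. Attaching to the disc a band with $\pm1$ half-twists along each chord gives the plumbed surface bounded by $L_\Gamma$. This inserts one crossing along each chord and produces a connected alternating diagram. In one of its Tait graphs the positive chords correspond to the edges of a spanning tree. Up to signs, $R$ records which of them lie on the fundamental cycle of each remaining edge. The signs are irrelevant because $\Gamma$ is a forest. Hence the chessboard lattices of $L_\Gamma$ and its mirror have Gram matrices $\Id+RR^t$ and $\Id+R^tR$. Nugatory crossings only add summands $\Z$, which do not affect cubiquity.

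\medskip
\noindent\textbf{The obstruction. }
Condition $(4)$ of Theorem~\ref{t:main} is equivalent to the following.
\begin{itemize}
\item[$(4')$] $L$ has finite index in a unimodular lattice $I$ in which the orthogonal complements of $A^+$ and of $A^-$ are both diagonalizable.
\end{itemize}
Indeed, $(4')$ says that there are sets $B^+$ and $B^-$, of vectors of square $1$ and $-1$ respectively, such that $A^+\cup B^-$ and $B^+\cup A^-$ are orthogonal bases of $I$. The matrix of products between these two bases lies in $O(n,m;\Z)$ and has upper right block $R$. Conversely, such a matrix defines the first basis in terms of the second.

We use Elkies' theorem \cite{El}: a definite unimodular lattice of rank $r$ whose characteristic vectors all satisfy $|\xi^2|\geq r$ is diagonalizable. We also use these properties of the correction terms of a rational homology sphere $Y$ \cite{OS}. One has $d(-Y,\mathfrak s)=-d(Y,\mathfrak s)$. If $(Y,\mathfrak s)$ bounds $(X,\mathfrak t)$, then $4d(Y,\mathfrak s)\equiv c_1(\mathfrak t)^2-\sigma(X)\pmod 8$. If $X$ is negative definite, then $c_1(\mathfrak t)^2+b_2(X)\leq4d(Y,\mathfrak s)$.

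\begin{prop}\label{p:obs}
Each of the conditions $(2)$ and $(3)$ of Theorem~\ref{t:main} implies $(4')$.
\end{prop}
\begin{proof}
Assume $(2)$. Identify $H^2(Y_\Gamma)$ with $L^*/L$, and spin$^c$ structures with characteristic covectors of $L$ modulo $2L$. Let $I\subseteq L^*$ be the preimage of the given subgroup, and let $\kappa$ represent a point of the given orbit. For $y\in I$ we have $(\kappa+2y)^2\equiv\kappa^2\pmod8$, so $\kappa\cdot y+y^2\in2\Z$. Polarizing shows that $I$ is integral. It is unimodular because of its index, and $\kappa$ is a characteristic vector of $I$.

Let $\xi$ be characteristic in $(A^+)^\perp\subseteq I$. Then $\xi+\sum_{p\in A^+}p$ lies in $\kappa+2I$. Hence $\xi$ defines a spin$^c$ structure on $X^-$ whose restriction belongs to the orbit, and $\xi^2+m\leq0$. By Elkies' theorem $(A^+)^\perp$ is diagonalizable. The same argument with $-X^+$ applies to $(A^-)^\perp$.

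Now assume $(3)$, so that $\Lambda_\Gamma\subseteq\Z^n$ meets every unit cube. Put $I:=\Z^n\oplus\Z A^-\supseteq L$. We only need to consider $(A^+)^\perp$. Let $\xi$ be characteristic in it, and let $\kappa:=\xi+\sum_{p\in A^+}k_pp$ with all $k_p$ odd. Then $\kappa$ is characteristic in $I$. Varying the $k_p$ changes its $\Z^n$-component by an arbitrary element of $2\Lambda_\Gamma$. By cubiquity we can choose them so that this component has all its entries equal to $\pm1$. Then
$$\xi^2+n\ \leq\ \kappa^2\ =\ n-\sum_{q\in A^-}(\kappa\cdot q)^2\ \leq\ n-m,$$
and Elkies' theorem applies again.
\end{proof}

\noindent\textbf{Systems. }
A \textbf{system} $\Sy$ consists of the following data.
\begin{itemize}
\item A unimodular lattice $I$, with families $A^+,B^+$ of vectors of square $1$ and $A^-,B^-$ of vectors of square $-1$, such that $A^+\cup B^-$ and $A^-\cup B^+$ are orthogonal bases. We put $A:=A^+\sqcup A^-$ and $B:=B^+\sqcup B^-$.
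\item A finite family $\Omega$ of vectors of $I$, the \textbf{extra vertices}. The \textbf{vertices of $\Sy$} are the elements of $A\sqcup\Omega$.
\item A forest $\F$ whose vertices are the elements of $A$ and two \textbf{halves} $\omega^+,\omega^-$ for each $\omega\in\Omega$. Every edge of $\F$ joins a positive vertex to a negative one.
\end{itemize}
We require that identifying $\omega^+$ with $\omega^-$, for all $\omega$, turns $\F$ into the graph without loops that has $|u\cdot u'|$ edges between any two distinct vertices $u,u'$ of $\Sy$.

Note that $|A|=|B|=\operatorname{rk}I$. Condition $(4')$ says that $\Gamma$ is the forest of a system with $\Omega=\emptyset$. We write $N(u)$ for the set of neighbors of $u$ in $\F$, and put $y\cdot\omega^\pm:=y\cdot\omega$. The degree of $\omega\in\Omega$ is the sum of the degrees of its halves. We call $\omega$ \textbf{two-sided} if neither half is isolated. The \textbf{complexity} of $\Sy$ is the triple
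$$\bigl(|A|,\ \text{number of two-sided vertices},\ |\Omega|\bigr),$$
ordered lexicographically. We will freely replace vectors of $A$, $B$ and $\Omega$ by their negatives. We may also \textbf{reverse} a system, that is, change the sign of the form and interchange the superscripts $+$ and $-$.

\medskip
\noindent\textbf{Contractions. }
A \textbf{contraction} is one of the following three operations. Each turns $\Sy$ into a system $\Sy'$ of smaller complexity.

\smallskip
\noindent(C1) \textbf{Blow-down.} Suppose that $a\in A$ has no neighbor in $A$ and has degree at most $1$. Then $a$ is orthogonal to the vectors of $A$ of the opposite sign, so $a=\pm b$ for some $b\in B$. Delete $a$ and $b$, and project everything to $a^\perp$.

\smallskip
\noindent(C2) \textbf{Absorption.} Suppose that $F\in I$ satisfies $F^2=0$, has product $\pm1$ with some $p\in A^+$ and some $q\in A^-$, and is orthogonal to all the other vertices of $\Sy$. Choose signs so that $F\cdot p=F\cdot q=1$. Expanding in the two bases gives $F=p\pm z=-q\pm x$, with $z\in B^-$ and $x\in B^+$. Delete $p,q$ from $A$ and $x,z$ from $B$, add the extra vertex $\omega_0:=p-q$, and pass to $F^\perp/F$. In the forest, rename $p$ and $q$ as $\omega_0^+$ and $\omega_0^-$. Delete the edge between them, if there is one. Whenever $p\cdot\omega=q\cdot\omega\neq0$, delete also the two edges that join $p$ and $q$ to the halves of $\omega$.

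\smallskip
For the last operation, call $y\in I$ \textbf{visible} in a system if $\pm y$ is a vertex, or if $y=u-d$, where $\pm u$ is a vertex, $\pm d\in A$, $u^2=d^2=u\cdot d$, and $u$ and $d$ are distinct vertices with no common neighbor.

\smallskip
\noindent(C3) \textbf{Exchange.} Let $\Sy'$ be a system of smaller complexity with the same $I$, $A$ and $B$, obtained by deleting one extra vertex $\omega$ and adding at most one new extra vertex. Suppose that one of the following holds:
\begin{itemize}
\item $\omega=0$, or $\omega$ is visible in $\Sy'$;
\item $\omega=y+y'$, where $y$ is visible in $\Sy'$, $\pm y'$ is a vertex of $\Sy'$, and $y\cdot y'=0$; moreover at most one vertex of $\Sy'$ has nonzero product with both $y$ and $y'$, and both products are then $\pm1$.
\end{itemize}
Then we say that $\Sy'$ is obtained by an exchange. Deleting $\omega$ and adding nothing always gives a system of smaller complexity.

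\begin{thm}\label{t:contr}
Every system with at least one vertex admits a contraction.
\end{thm}

Thus every system contracts in finitely many steps to the empty one. Read backwards, this describes recursively all the forests in Theorem~\ref{t:main}.

\begin{exm}
Let $\Gamma$ have one negative vertex $q$ and three positive leaves $p_1,p_2,p_3$, so that $Y_\Gamma=L(4,1)$. Let $I$ have the basis $x_1,x_2,x_3,q$. Put $p_i=x_j+x_k-q$ for $\{i,j,k\}=\{1,2,3\}$, and $B^-=\{x_1+x_2+x_3-2q\}$. The vector $F=x_1-p_2$ allows us to absorb $p_3$ and $q$. Two blow-downs then leave only a zero extra vertex, which we delete.
\end{exm}

\section{Existence of rational homology balls}\label{s:balls}

A \textbf{realization} of a system $\Sy$ is a closed, oriented, simply connected smooth $4$-manifold $Z$ with $b_2(Z)=|A|$, together with an oriented embedded sphere $S_u\subset Z$ for each vertex $u$ of $\Sy$. We require that $S_u\cdot S_{u'}=u\cdot u'$ for all $u,u'$, and that distinct spheres meet transversely, without triple points, in exactly $|u\cdot u'|$ points. Any further sphere in general position is said to meet $S_u$ \textbf{minimally} if all their intersection points have the same sign.

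\begin{lem}\label{l:real}
Let $\Sy'$ be obtained from $\Sy$ by a contraction. If $\Sy'$ has a realization, then so does $\Sy$.
\end{lem}
\begin{proof}
Let $Z'$ and the spheres $S_u$ realize $\Sy'$.

(C1) Blow up $Z'$ with the sign of $a^2$. Do it at a generic point if $a$ is isolated, and at a generic point of $S_\omega$ if $a$ is adjacent to $\omega$. The exceptional sphere, suitably oriented, is $S_a$.

(C2) Put $S:=S_{\omega_0}$. For each $\omega$ with $p\cdot\omega=q\cdot\omega\neq0$, perform a finger move of $S$ through $S_\omega$. Now, for each other vertex $u$, the sphere $S$ meets $S_u$ in $|p\cdot u|$ points of sign $p\cdot u$ and in $|q\cdot u|$ points of sign $-q\cdot u$. Call these $p$-points and $q$-points. If $p\cdot q\neq0$, add to $S$ a local self-intersection of sign $-p\cdot q$, and regard one of its preimages as a $p$-point and the other as a $q$-point. Since $\omega_0^2=-2p\cdot q$, the normal Euler number of $S$ is now $0$.

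Choose a simple closed curve $\gamma$ on $S$ separating the $p$-points from the $q$-points. Identify a neighborhood of $\gamma$ with $S^1\times D^3$, so that it meets $S$ in $S^1\times D^1$, and replace it with $D^2\times S^2$. The new manifold $Z$ is simply connected and has $b_2(Z)=b_2(Z')+2$. Capping off with $D^2\times S^0$ splits $S$ into two embedded spheres, with normal Euler numbers $k$ and $-k$. Changing the trivialization of the normal bundle of $S$ along $\gamma$ changes $k$ by any integer. So we may give Euler number $1$ to the sphere containing the $p$-points. This sphere is $S_p$, and the other one, with reversed orientation, is $S_q$.

(C3) We take $Z=Z'$. It suffices to represent $\omega$, as a combination of the classes $[S_u]$, by an embedded sphere that meets all the $S_u$ minimally. We then discard the sphere of the added vertex, if there is one. For $\omega=0$ a small unknotted sphere will do.

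Every visible class $y$ is represented by such a sphere. If $\pm y$ is a vertex, take a push-off of its sphere. If $y=u-d$, blow down $S_d$. The image of $S_u$ has square $0$, so it has a disjoint push-off, which misses the blown-down point. Back in $Z$, this push-off represents $u-d$ and misses $S_u$ and $S_d$. It meets the other neighbors of $u$ as $S_u$ does, and it meets each other neighbor of $d$ once. These intersections are minimal because $u$ and $d$ have no common neighbor.

Finally let $\omega=y+y'$. The sphere just built for $y$ misses the sphere of the vertex $\pm y'$, since $y\cdot y'=0$. Hence it also misses a close push-off $S'$ representing $y'$. At most one $S_u$ meets both spheres, each in one point. If the two points have opposite signs, tube the two spheres together along an arc in $S_u$ that joins the points and avoids all other intersections. This removes both points. In all other cases, tube them along an arc disjoint from the $S_u$.
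\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Assume $(1)$. The spin$^c$ structures that extend over the ball form an orbit as in $(2)$, and their correction terms vanish \cite{OS}. Moreover $(3)$ holds by \cite[Theorem~1]{GO}, applied to $L_\Gamma$ or to its mirror. By Proposition~\ref{p:obs}, each of $(2)$ and $(3)$ implies $(4)$.

Assume $(4)$, so that $\Gamma$ is the forest of a system with no extra vertices. The empty system is realized by $S^4$. By Theorem~\ref{t:contr}, Lemma~\ref{l:real} and induction on the complexity, every system has a realization. Let $Z$ realize ours. A regular neighborhood of the spheres, with its components joined by arcs, is a copy of $M_\Gamma$. Let $W$ be the closure of its complement. The form of $M_\Gamma$ is nondegenerate of rank $b_2(Z)$, so $H_2(M_\Gamma;\Q)\to H_2(Z;\Q)$ is an isomorphism. As $Z$ is simply connected and $Y_\Gamma$ is a rational homology sphere, the Mayer--Vietoris sequence shows that $-W$ is a rational homology ball bounded by $Y_\Gamma$. Finally, $H_1(W,Y_\Gamma;\Z)=H_1(Z,M_\Gamma;\Z)=0$.
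\end{proof}

Condition $(1)$ is unchanged when all the weights change sign. So the theorem applies to either chessboard lattice, and Corollary~\ref{c:GO} follows.

\section{Reduced systems}\label{s:red}

In the rest of the paper we prove Theorem~\ref{t:contr} by contradiction. We fix a system $\Sy$ that has at least one vertex and is \textbf{reduced}, meaning that it admits no contraction. In particular:
\begin{itemize}
\item[(R1)] No $a\in A$ is isolated, and if $a$ is a leaf of $\F$ then its neighbor lies in $A$.
\item[(R2)] There is no vector $F$ as in (C2).
\item[(R3)] No extra vertex $\omega$ equals $0$ or $\pm a$ with $a\in A$. Nor does it equal $\pm u\pm u'$, where $u,u'\neq\omega$ are distinct non-adjacent vertices of $\Sy$ which have, apart from $\omega$, at most one common neighbor, joined to each by a single edge.
\end{itemize}
By (R3), $A\neq\emptyset$. We will constantly use that two vertices of the forest $\F$ have at most one common neighbor.

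For $y\in I$ put $\alpha^\pm(y):=\sum_{a\in A^\pm}(y\cdot a)^2$ and $\beta^\pm(y):=\sum_{b\in B^\pm}(y\cdot b)^2$. Expanding $y$ in the two bases gives
\begin{equation}\label{e:ab}
y^2=\alpha^+-\beta^-=\beta^+-\alpha^-,\qquad\text{hence}\qquad\alpha^++\alpha^-=\beta^++\beta^-.
\end{equation}
The \textbf{neighbors} of $b\in B$ are the other elements $u$ of $B\sqcup\Omega$ with $b\cdot u\neq0$. Its \textbf{degree} $\deg b$ is the sum of the numbers $(b\cdot u)^2$ over its neighbors.

Let $\od y^+$ [resp.\ $\od y^-$] be the set of positive [resp.\ negative] vertices $u$ of $\F$ with $y\cdot u$ odd. We write $+$ for the symmetric difference of sets, so that $\od y^\pm$ is additive in $y$. For $a\in A^\mp$ we have $\od a^\pm=N(a)$. For $b\in B^\pm$ we abbreviate $\od b:=\od b^\pm$. The other set $\od b^\mp$ contains only halves, since $b$ is orthogonal to $A^\mp$.

\begin{lem}\label{l:basic}
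\begin{itemize}
\item[$(1)$] If $\alpha^+(y)+\alpha^-(y)\leq1$, then $y=0$ or $\pm y\in A$.
\item[$(2)$] For $b\in B$ we have $|\od b|\leq1+\deg b$. If $\deg b\leq2$, then equality holds and all the products of $b$ with vertices of $\Sy$ are $0$ or $\pm1$.
\item[$(3)$] Every $b\in B$ has positive degree. If $\deg b=1$, its neighbor lies in $B$.
\item[$(4)$] $\sum_{b\in B}\deg b=\sum_{a\in A}\deg a$.
\end{itemize}
\end{lem}
\begin{proof}
$(1)$ By \eqref{e:ab} one of $\beta^\pm$ vanishes, so $y$ lies in the span of $A^+$ or of $A^-$.

$(2)$ Applying \eqref{e:ab} to $b$ gives
\begin{equation}\label{e:deg}
\sum_{a\in A}(b\cdot a)^2+\sum_{\omega\in\Omega}(b\cdot\omega)^2=1+\deg b,
\end{equation}
from which the claims follow.

$(3)$ If $b$ has no neighbor in $B$, then $b=\pm a$ for some $a\in A$ with no neighbor in $A$. Then $\deg b=\deg a\geq2$ by (R1).

$(4)$ Sum \eqref{e:deg} over $b$. By \eqref{e:ab}, $\sum_b(a\cdot b)^2$ is one more than the number of neighbors of $a$ in $A$, and $\sum_b(\omega\cdot b)^2=\sum_a(\omega\cdot a)^2$. So the left side sums to $\sum_a(1+\deg a)$. Now use $|A|=|B|$.
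\end{proof}

We call a two-sided vertex of degree $3$ \textbf{thin}.

\begin{lem}\label{l:thin}
Every extra vertex has degree at least $2$, and every two-sided one has degree at least $3$. If $\omega$ is thin then, after possibly reversing the system and changing signs, there is $v\in B^-$ such that one of the following holds.
\begin{itemize}
\item[(I)] $\omega=v+c$, where $\omega^-$ is a leaf whose neighbor is $c\in A^+$. In this case $\od\omega^-=N(\omega^+)$, a set of two vertices.
\item[(II)] $\omega=v$, where $\omega^-$ is a leaf whose neighbor is a half $\eta^+$, and both neighbors of $\omega^+$ lie in $A$. In this case $\od\omega^-=N(\omega^+)\cup\{\omega^-,\eta^-\}$.
\item[(III)] $\omega=v+c_1+c_2$, where $c_1,c_2\in A^+$ are the neighbors of $\omega^-$, and $\omega^+$ is a leaf whose neighbor is some $s\in A^-$. In this case $\od\omega^-=\{s,\omega^-\}$.
\end{itemize}
\end{lem}
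\begin{proof}
Here $\alpha^\pm:=\alpha^\pm(\omega)$ counts the neighbors of $\omega$ in $A^\pm$. By Lemma~\ref{l:basic}\,$(1)$ and (R3) we have $\alpha^++\alpha^-\geq2$, which gives the first claim.

Let $\omega$ be two-sided of degree at most $3$, so that $\alpha^\pm\leq2$. If $\beta^-=0$, then $\omega$ is a signed sum of at most two neighbors of $\omega^-$, and these have no other common neighbor. This contradicts (R3). Thus $\beta^-\geq1$, and likewise $\beta^+\geq1$.

Suppose $\alpha^++\alpha^-=2$, so that $\beta^+=\beta^-=1$. If $\alpha^+=\alpha^-=1$, then $\omega^2=0$. By (R2), applied to $F=\omega$, there is a third edge at $\omega$. Up to reversal it is at $\omega^+$, and we get (I). Otherwise, up to reversal, $(\alpha^+,\alpha^-)=(0,2)$, and we get (II).

Suppose $\alpha^++\alpha^-=3$. Up to reversal $\beta^-=1$. Then we get (I) if $\alpha^+=1$ and (III) if $\alpha^+=2$.

The formulas for $\od\omega^-$ follow, since $\omega^2=0,-1,1$ in the three cases.
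\end{proof}

For each thin $\omega$ we fix a vector $v(\omega):=v$ as in the lemma. Note that $v(\omega)\cdot\omega=\pm1$. For a connected component $K$ of the graph on $B$, put
$$e(K):=\sum_{\{b,b'\}\subseteq K}(b\cdot b')^2,\qquad k(K):=\sum_{b\in K,\ \omega\in\Omega}(b\cdot\omega)^2,$$
where the first sum is over pairs of distinct elements. Let $j(K)\leq k(K)$ be the number of thin vertices $\omega$ with $v(\omega)\in K$.

\begin{lem}\label{l:tree}
Some component $K$ satisfies $e(K)=|K|-1$ and $k(K)-j(K)\leq1$.
\end{lem}
\begin{proof}
Discard the isolated halves from $\F$. What remains is a nonempty forest, so the sum of $\deg u-2$ over its vertices is at most $-2$. By Lemma~\ref{l:thin}, the remaining halves of an extra vertex contribute $-1$ to this sum if the vertex is thin, and at least $0$ otherwise. By Lemma~\ref{l:basic}\,$(4)$,
$$\sum_K\bigl(2e(K)-2|K|+k(K)\bigr)=\sum_{b\in B}(\deg b-2)=\sum_{a\in A}(\deg a-2)\leq-2+\sum_Kj(K).$$
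So $2(e(K)-|K|)+k(K)-j(K)<0$ for some $K$. Since $e(K)\geq|K|-1$, the lemma follows.
\end{proof}

We fix such a component $K$. It is a tree, and adjacent vertices in it have product $\pm1$. We enlarge it to a tree $\K$ as follows. For each thin $\omega$ with $v(\omega)\in K$, attach at $v(\omega)$ a leaf labelled $\omega$. If $k(K)-j(K)=1$, there is exactly one more pair $(b,\omega)\in K\times\Omega$ with $b\cdot\omega\neq0$. In that case attach one more leaf at $b$, the \textbf{root}. Every $b\in K$ has degree $\deg b$ in $\K$.

The leaves of $\K$ other than the root are called \textbf{tips}. Thus a tip is either a thin vertex or an element of $K$ of degree $1$. By Lemma~\ref{l:basic}\,$(3)$ the tree $\K$ has an edge, so there is at least one tip.

\section{Tails}\label{s:tails}

We now show that every tip lies within distance two of a vertex of degree at least $3$, and we describe the path that leads to it.

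\begin{lem}\label{l:tail1}
If $\omega$ is thin, then $\deg v(\omega)\geq3$.
\end{lem}
\begin{proof}
Write $v=v(\omega)$ and suppose $\deg v\leq2$, so that $|\od v|\leq3$. In case (II) the set $\od v=\od\omega^-$ has four elements, which is impossible.

In case (I) we have $\od v=N(\omega^+)+N(c)$, and $\deg c\geq2$ by (R1). So $\omega^+$ and $c$ have a common neighbor $g_1$, and $\deg c\leq3$. If $\deg c=2$, then $\deg v=1$ although $v\cdot\omega\neq0$, against Lemma~\ref{l:basic}\,$(3)$. Hence
$$N(\omega^+)=\{g_1,g_2\},\qquad N(c)=\{\omega^-,g_1,g_3\},\qquad\od v=\{\omega^-,g_2,g_3\}.$$
Delete $\omega$ and add $v$ as an extra vertex, with $v^+$ joined to $g_2$ and $g_3$, and $v^-$ isolated. This gives a forest, because the path $g_2,\omega^+,g_1,c,g_3$ has been broken. By Lemma~\ref{l:basic}\,$(2)$ we obtain a system, and it has fewer two-sided vertices. We have $\omega=v+c$ and $v\cdot c=0$, and only $g_3$ has nonzero product with both $v$ and $c$. So this is an exchange, a contradiction.

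In case (III) put $O_i:=N(c_i)\setminus\{\omega^-\}$. These two sets are disjoint, and they are nonempty by (R1). We have $\od v=\{\omega^-\}+\{s\}+O_1+O_2$. Thus $s$ lies in one of them, say $s\in O_1$, and $|O_1|\leq2$. Moreover $v\cdot s=0$ by Lemma~\ref{l:basic}\,$(2)$. Consider
$$F:=\omega-c_1=v+c_2.$$
It satisfies $F^2=0$, $F\cdot c_2=1$ and $F\cdot s=F\cdot\omega=0$. Apart from $c_2$, it can have nonzero product only with the vertex of $O_1\setminus\{s\}$, if there is one. If there is such a vertex and it lies in $A$, then $F$ contradicts (R2). Otherwise $F$ contradicts Lemma~\ref{l:basic}\,$(1)$.
\end{proof}

\begin{lem}\label{l:tail2}
Let $x\in K$ have degree $1$, and let $z\in K$ be its neighbor. Up to signs $x=z+t+t'$, where $t,t'\in A$ have the same sign as $x$ and have degree at least $2$. Moreover, one of the following holds.
\begin{itemize}
\item[(IV)] $\deg z\geq3$ and $\od z=N(t)+N(t')$.
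\item[(V)] $\deg z=2$, and the other neighbor $v$ of $z$ lies in $K$ and has degree at least $3$. After possibly interchanging $t$ and $t'$,
$$N(t)=\{g_0,c_1\},\qquad N(t')=\{g_0,c_2,c_3\},\qquad(t+t')\cdot g_0=0,$$
with $c_1,c_2,c_3\in A$, and $z=\pm c_1\pm c_2\pm c_3\pm x\pm v$. The sets $O_i:=N(c_i)\setminus\{t,t'\}$ are nonempty and
$$\od v=\{t'\}\sqcup O_1\sqcup O_2\sqcup O_3.$$
\end{itemize}
\end{lem}
\begin{proof}
By Lemma~\ref{l:basic}\,$(3)$ the vector $x$ is orthogonal to $\Omega$. By \eqref{e:deg} it has product $\pm1$ with exactly two vectors $t,t'\in A$. This gives the expansion of $x$, and $\od z=N(t)+N(t')$.

We claim that neither $t$ nor $t'$ is a leaf, and that neither is adjacent to a leaf belonging to $A$. If $t$ is a leaf, then its neighbor $g$ lies in $A$ by (R1), and we put $F:=x-t$. If $g\in A$ is a leaf adjacent to $t$, we put $F:=x\pm g$, with the sign that makes $F\cdot t=0$. In both cases $F^2=0$, and $F$ has product $\pm1$ with $t'$ and $g$ and is orthogonal to all other vertices. This contradicts (R2) and proves the claim.

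If $\deg z\geq3$ we have (IV), so suppose $\deg z\leq2$. Then $|N(t)+N(t')|=1+\deg z\leq3$. Hence $t$ and $t'$ have a common neighbor $g_0$, and their degrees are $(2,2)$ or, up to order, $(2,3)$. By Lemma~\ref{l:basic}\,$(2)$ we have $(t+t')\cdot g_0=0$.

Suppose the degrees are $(2,2)$, and let $c_1,c_2$ be the other neighbors of $t,t'$. Then $\deg z=1$, so $c_1,c_2\in A$ and $z=\pm c_1\pm c_2\pm x$. Thus $\{t,t'\}=\od x=N(c_1)+N(c_2)$. But $c_1$ and $c_2$ are not leaves and have no common neighbor, so the last set has at least four elements. This is a contradiction.

So the degrees are $(2,3)$. With the notation of (V), $\od z=\{c_1,c_2,c_3\}$ and $\deg z=2$. Suppose that the second neighbor of $z$ is an extra vertex $\omega$. Then one $c_i$ is a half of $\omega$, the other two, $c_j$ and $c_k$, lie in $A$, and $z=\pm c_j\pm c_k\pm x$. It follows that $N(c_j)+N(c_k)$ consists of $t$, $t'$ and the other half of $\omega$. If $\{j,k\}=\{2,3\}$, this set does not contain $t'$. Otherwise it has at least four elements. Both are impossible.

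Hence the second neighbor is some $v\in K$, all the $c_i$ lie in $A$, and $z$ has the stated expansion. Therefore
$$\od v=N(c_1)+N(c_2)+N(c_3)+\{t,t'\}=\{t'\}\sqcup O_1\sqcup O_2\sqcup O_3.$$
The $O_i$ are nonempty by the claim, so $\deg v\geq3$.
\end{proof}

The path in $\K$ from a tip to the nearest vertex $v$ of degree at least $3$ will be called a \textbf{tail at $v$}. By Lemmas~\ref{l:tail1} and~\ref{l:tail2} every tip has a tail, of one of the types (I)--(V). In type (IV) the vertex $v$ is $z$.

Suppose that $v\in B^-$, and let $w$ be the neighbor of $v$ on the tail. Thus $w=\omega$ in types (I)--(III), $w=x$ in type (IV), and $w=z$ in type (V). After changing the sign of $w$ if necessary,
\begin{equation}\label{e:w}
w=v+\xi\quad\text{in types (I)--(IV)},\qquad w=v+\xi\pm x\quad\text{in type (V)}.
\end{equation}
Here $\xi$ is a signed sum of distinct vectors of $A^+$, which we call the \textbf{centers} of the tail. There are $1,0,2,2,3$ centers in the five types. In types (IV) and (V) the vector $w$ is orthogonal to $\Omega$.

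\section{Proof of Theorem~\ref{t:contr}}\label{s:proof}

Since there is a tip, the tree $\K$ has a vertex of degree at least $3$. Let $v$ be such a vertex, as far as possible from the root, or from any fixed vertex if there is no root. At least two branches at $v$ contain neither the root nor a vertex of degree at least $3$. They are therefore tails at $v$. So the following proposition gives the contradiction that proves Theorem~\ref{t:contr}.

\begin{prop}
No vertex $v$ of $\K$ has two tails.
\end{prop}
\begin{proof}
Up to reversal, $v\in B^-$. Suppose that there are two tails at $v$, with data $w,\xi$ and $w',\xi'$ as in \eqref{e:w}. Then
\begin{equation}\label{e:ww}
w\cdot w'=\xi\cdot\xi'-1.
\end{equation}
If one of $w,w'$ comes from a tail of type (IV) or (V), then $w\cdot w'=0$, because $w$ and $w'$ are then either two distinct vectors of $B^+$, or such a vector and an extra vertex.

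\smallskip
\textbf{First case:} \emph{one tail has type} (II). Say $w=\omega=v$. By \eqref{e:ww}, $w\cdot w'=-1$. So $w'$ is an extra vertex $\eta$, and $\eta^+$ is the neighbor of $\omega^-$. In types (II) and (III) the positive half has no neighbor outside $A$. Hence $\eta$ has type (I), and $\eta=\omega+c$ with $\omega\cdot c=0$. Apart from $\eta$, the neighbors of $\omega$ are the two neighbors of $\omega^+$, and at most one of them is adjacent to $c$. This contradicts (R3).

\smallskip
From now on no tail has type (II). In types (I) and (III) the negative half has no neighbor outside $A$, so two such extra vertices are not adjacent. Thus $w\cdot w'=0$ in all the remaining cases. By \eqref{e:ww}, $\xi\cdot\xi'=1$, so the two tails have a common center.

\smallskip
\textbf{Second case:} \emph{one tail has type} (V). We use the notation of Lemma~\ref{l:tail2} for this tail. Let $c_i$ be a common center, and let $\{i,j,k\}=\{1,2,3\}$. The set $\od v$ contains $O_j$ and $O_k$. These are disjoint from $N(c_i)$, and they are at distance at least $4$ from each other in $\F$.

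If the other tail has type (I) or (IV), then $\od v\subseteq N(c_i)\cup N(u)$ for a single vertex $u$ of $\F$. This is impossible, since $N(u)$ cannot meet both $O_j$ and $O_k$.

If it has type (III), with extra vertex $\omega$ and centers $c_i$ and $d$, then $\od v\subseteq\{s\}\cup N(c_i)\cup N(d)$. The half $\omega^-$ is adjacent to $c_i$ and $d$, and it differs from $t$ and $t'$, which lie in $A$. So $c_i$ separates $N(d)$ from $O_j\cup O_k$. Hence $O_j\cup O_k\subseteq\{s\}$, which is impossible.

Suppose that it also has type (V), with tip $x'$. The set $\od v$ determines $t'$, as its only element lying on the path in $\F$ between two others. It also determines $t$, as the midpoint between $t'$ and the elements at distance $4$ from $t'$. So both tails have the same $t$, $t'$ and $g_0$. The condition $(t+t')\cdot g_0=0$ fixes the relative sign of $t$ and $t'$. Therefore $t+t'=\pm x'\pm w'$. This vector is orthogonal to $x$, whereas $x\cdot(t+t')=\pm2$, a contradiction.

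\smallskip
\textbf{Third case:} \emph{both tails have type} (I), (III) \emph{or} (IV). Each has at most two centers, and $\xi\cdot\xi'=1$. So they share exactly one center $c$, with the same sign. Write
$$w=v+c+d,\qquad w'=v+c+d',$$
where $d$ and $d'$ are the remaining centers, with suitable signs, or $0$ in type (I). Put
$$y:=v+c=w-d=w'-d',$$
and note that $y^2=0$. The first tail gives
$$\od y^-=\begin{cases}N(\omega^+)&\text{in type (I)},\\ \{s\}+O,\ \text{ where }O:=N(d)\setminus\{\omega^-\}\neq\emptyset,&\text{in type (III)},\\ N(d)&\text{in type (IV)}.\end{cases}$$
The second tail gives the analogous formula, and we mark its data with primes. In types (I) and (IV) this is the set of neighbors of a vertex of degree at least $2$. Two distinct vertices of $\F$ cannot have two common neighbors, so one of the tails has type (III). Say it is the first.

\emph{The second tail has type} (I) \emph{or} (IV). Then $\{s\}+O=N(u)$, where $u$ is $\omega'^+$ or $d'$ respectively. The set $N(u)$ has at least two elements, and at most one of them lies in $O$. It follows that, for some vertex $u_0\neq s$ of $\F$,
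$$N(d)=\{\omega^-,u_0\},\qquad N(u)=\{s,u_0\}.$$

In type (I) we have $\omega=\omega'+d$ and $\omega'\cdot d=0$. Apart from $\omega$, the only common neighbor of $\omega'$ and $d$ is $u_0$, and the edges to it are single. This contradicts (R3).

In type (IV), $w'$ is a vector $x\in B^+$. It has product $1$ with $c$ and $d'$, and it is orthogonal to all the other vertices. Delete $\omega$ and add $x$ as an extra vertex, with $x^-$ joined to $c$ and $d'$, and $x^+$ isolated. This gives a forest, because the path $c,\omega^-,d,u_0,d'$ has been broken. So we obtain a system with fewer two-sided vertices. In it $y=x-d'$ is visible, and it has nonzero product, equal to $\pm1$, only with $c$, $s$ and $u_0$. The vertex $d$ has nonzero product only with itself and $u_0$. Since $\omega=y+d$, this is an exchange, a contradiction.

\emph{The second tail has type} (III). The path $d,\omega^-,c,\omega'^-,d'$ shows that $O$ and $O'$ are disjoint. They are nonempty and $O+O'=\{s\}+\{s'\}$. So $s\neq s'$, and $O$ and $O'$ are the sets $\{s\}$ and $\{s'\}$ in some order.

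Suppose $O=\{s\}$ and $O'=\{s'\}$. Then $y=\omega-d$ is orthogonal to $A^-\setminus\{s\}$, and $y=\omega'-d'$ is orthogonal to $A^-\setminus\{s'\}$. So the only vector of $A$ that has nonzero product with $y=v+c$ is $c$. As $y^2=0$, this contradicts Lemma~\ref{l:basic}\,$(1)$.

Hence $O=\{s'\}$ and $O'=\{s\}$. Delete $\omega$. In the resulting system the neighbors of $\omega'$ are $c,d',s'$, and those of $d'$ are $\omega',s$. Since $\omega'^2=d'^2=\omega'\cdot d'=1$, the class $y=\omega'-d'$ is visible. It has nonzero product, equal to $\pm1$, only with $c$, $s$ and $s'$. The vertex $d$ has nonzero product only with itself and $s'$. Since $\omega=y+d$, this is again an exchange, and this contradiction completes the proof.
\end{proof}

\begin{thebibliography}{CSSSZ}

\bibitem[AGLL]{AGLL} \textsc{P. Aceto, M. Golla, K. Larson, A. G. Lecuona}, \emph{Surgeries on torus knots, rational balls, and cabling}, arXiv:2008.06760.

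\bibitem[BS]{BS} \textsc{F. Bonahon, L. C. Siebenmann}, \emph{New geometric splittings of classical knots and the classification and symmetries of arborescent knots}, manuscript (2010).

\bibitem[BrS]{BrS} \textsc{V. Brejevs, J. Simone}, \emph{On chain link surgeries bounding rational homology balls and $\chi$-slice $3$-braid closures}, arXiv:2301.06573.

\bibitem[CSSSZ]{CSSSZ} \textsc{E. Choi, N. Saglam, J. Simone, K. Stuopis, H. Zhou}, \emph{Cubiquitous lattices and branched covers bounding rational balls}, arXiv:2405.00500.

\bibitem[tDP]{tDP} \textsc{T. tom Dieck, T. Petrie}, \emph{Homology planes and algebraic curves}, Osaka J. Math. \textbf{30} (1993), 855--886.

\bibitem[Do]{Do} \textsc{S. K. Donaldson}, \emph{The orientation of Yang--Mills moduli spaces and $4$-manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

\bibitem[El]{El} \textsc{N. D. Elkies}, \emph{A characterization of the $\Z^n$ lattice}, Math. Res. Lett. \textbf{2} (1995), 321--326.

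\bibitem[GJ]{GJ} \textsc{J. E. Greene, S. Jabuka}, \emph{The slice-ribbon conjecture for $3$-stranded pretzel knots}, Amer. J. Math. \textbf{133} (2011), 555--580.

\bibitem[GO]{GO} \textsc{J. E. Greene, B. Owens}, \emph{Alternating links, rational balls, and cube tilings}, arXiv:2212.06248.

\bibitem[Ki]{Ki} \textsc{R. Kirby} (ed.), \emph{Problems in low-dimensional topology}, in Geometric topology (Athens, GA, 1993), Amer. Math. Soc. (1997), 35--473.

\bibitem[Le1]{Le1} \textsc{A. G. Lecuona}, \emph{On the slice-ribbon conjecture for Montesinos knots}, Trans. Amer. Math. Soc. \textbf{364} (2012), 233--285; arXiv:0910.4601.

\bibitem[Le2]{Le2} \textsc{A. G. Lecuona}, \emph{Complementary legs and rational balls}, Michigan Math. J. \textbf{68} (2019), 637--649.

\bibitem[Li1]{Li1} \textsc{P. Lisca}, \emph{Lens spaces, rational balls and the ribbon conjecture}, Geom. Topol. \textbf{11} (2007), 429--472.

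\bibitem[Li2]{Li2} \textsc{P. Lisca}, \emph{Sums of lens spaces bounding rational balls}, Algebr. Geom. Topol. \textbf{7} (2007), 2141--2164.

\bibitem[Mo]{Mo} \textsc{J. M. Montesinos}, \emph{$4$-manifolds, $3$-fold covering spaces and ribbons}, Trans. Amer. Math. Soc. \textbf{245} (1978), 453--467.

\bibitem[Ne]{Ne} \textsc{W. D. Neumann}, \emph{A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves}, Trans. Amer. Math. Soc. \textbf{268} (1981), 299--344.

\bibitem[OSt]{OSt} \textsc{B. Owens, S. Strle}, \emph{Rational homology spheres and the four-ball genus of knots}, Adv. Math. \textbf{200} (2006), 196--216.

\bibitem[OSw]{OSw} \textsc{B. Owens, F. Swenton}, \emph{An algorithm to find ribbon disks for alternating knots}, arXiv:2102.11778.

\bibitem[OS]{OS} \textsc{P. Ozsv\'ath, Z. Szab\'o}, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. \textbf{173} (2003), 179--261.

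\end{thebibliography}

\end{document}
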